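\documentclass[12pt,oneside,reqno]{amsart}
\usepackage[top=2.5cm,bottom=2.5cm,left=3cm,right=3cm]{geometry}
\usepackage{mathtools,amssymb,enumitem}
\setlist{itemsep=1pt,topsep=4pt}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\Del}{Del}
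\DeclareMathOperator{\SL}{SL}

\title[Chow semistable limits of Calabi--Yau manifolds]
{Nonexistence of Asymptotically Chow Semistable Limits of Calabi--Yau Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14J32, 14L24; Secondary 14J10, 14K10}
\keywords{Calabi--Yau manifolds, Chow stability, geometric invariant theory,
degenerations, abelian varieties}

\begin{document}
\begin{abstract}
By work of Wang and Xu, the Chow semistable limits of a family of
canonically polarized varieties need not stabilize as the exponent of
the polarization grows. We settle the corresponding question for
Calabi--Yau manifolds of dimension at least three. In each such
dimension, we construct a family of simply connected Calabi--Yau
manifolds with no asymptotically Chow semistable limit, even after
base change. The obstruction is that the polarization of such a limit
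would have to be irrational. For totally degenerate principally
polarized abelian varieties, we show that such a limit exists exactly
when the monodromy form is matroidal. Otherwise, the number of
components of the semistable limits grows at least linearly with the
exponent.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:introduction}

Geometric invariant theory compactifies a moduli space of Chow stable
polarized varieties $(X,L)$ once an exponent $r$, and hence an
embedding by $|rL|$, has been chosen. For curves, the choice eventually
does not matter: for all large $r$, the semistable limits are the
Deligne--Mumford stable curves \cite{Mumford}. Koll\'ar asked whether
the limits also stabilize in higher dimension (see \cite[\S1]{WangXu}).
For canonically polarized varieties, Wang and Xu showed that they do
not \cite{WangXu}. In that setting there is only one candidate, the
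KSBA limit, and it can be asymptotically Chow unstable.

When the canonical class is trivial, the following results are known:
\begin{itemize}
\item In \cite{Donaldson}, Donaldson proved a criterion which, together
with Yau's theorem, shows that simply connected polarized Calabi--Yau
manifolds are asymptotically Chow stable. In \cite{Li}, Li gave an
algebraic proof for K3 surfaces, allowing ADE singularities.

\item In \cite[\S4]{OdakaFano}, Odaka showed that the limits minimizing
the degree of the CM line bundle are the semi-log-canonical ones with
numerically trivial canonical class; see also \cite[\S2.2]{Odaka}.
A given family usually has infinitely many such limits. Koll\'ar and
Xu select one by adding a divisor \cite{KollarXu}.

\item For abelian varieties, a semistable limit is known at each exponent:
\begin{itemize}
\item Nakamura constructed polystable limits using theta groups
\cite{Nakamura}.
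\item In \cite{Goto}, Goto constructed the corresponding
non-Archimedean balanced metrics in the totally degenerate case and
proved their convergence. Their uniqueness is left open there.
\end{itemize}
\end{itemize}

Thus a degeneration of Calabi--Yau manifolds usually offers infinitely
many candidates, and the instability of any one of them decides
nothing. If some candidate were always asymptotically Chow semistable,
GIT would provide limits which depend on neither an exponent nor an
auxiliary divisor. The search for such canonical limits is discussed
in \cite[\S1.2]{Odaka}.

We show that this fails in every dimension at least three. Let
$K=\bigcup_d\CC((t^{1/d}))$, with valuation ring $R$. A \emph{model}
of a polarized variety $(X,L)$ over $K$ is a flat projective $R$-scheme
$\cX$ with generic fiber $X$, together with an ample line bundle $\cM$
extending some positive power of $L$. This allows arbitrary finite base
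changes and imposes no condition on the special fiber $(\cX_0,\cM_0)$.

\begin{theorem}\label{thm:main}
For every $n\ge3$, there is a smooth family of polarized, simply
connected Calabi--Yau $n$-folds over a punctured neighborhood of
$0\in\mathbb A^1$, with $h^i(\cO)=0$ for $0<i<n$, having the following
property. For every model $(\cX,\cM)$ of its generic fiber over $K$,
the embedding of $\cX_0$ defined by $|\cM_0^{\otimes m}|$ is Chow
unstable for all sufficiently large $m$.
\end{theorem}

The families are explicit. For $n=3$, let $Z$ be a del Pezzo surface of
degree one, and let $Y=\PP^1\times Z$. One may take the double covers
\[
 z^2=G^2+tF,\qquad G\in H^0(Y,-K_Y),\quad F\in H^0(Y,-2K_Y),
\]
with $G$ and $F$ general, polarized by the pullback of
$\cO_{\PP^1}(12)\boxtimes\cO_Z(-7K_Z)$. The fiber at $t=0$ is a normal
crossing union of two smooth Fano threefolds.

For abelian varieties, we obtain a precise criterion and a stronger
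form of failure. A positive definite quadratic form $Q$ on a lattice
$M$ of rank $g$ is \emph{matroidal} if $Q=\sum_ip_i\ell_i^2$, where
$p_i>0$, $\ell_i\in M^\vee$, and any $g$ linearly independent forms
among the $\ell_i$ are a basis of $M^\vee$
\cite{ErdahlRyshkov,MeloViviani}.

\begin{theorem}\label{thm:abelian}
Let $(X,L)$ be a totally degenerate principally polarized abelian
variety over $K$, with monodromy form $Q$.
\begin{enumerate}
\item If $Q$ is matroidal, there is a model $(\cX,\cM)$ such that
$(\cX_0,\cM_0^{\otimes m})$ is Chow semistable for all sufficiently
large $m$.
\item If $Q$ is not matroidal, there is $c>0$ such that, for all
sufficiently large $r$, every Chow semistable limit of $X$ embedded by
$|rL|$ has at least $cr$ irreducible components.
\end{enumerate}
The second case occurs in dimension $g$ if and only if $g\ge4$.
\end{theorem}

\begin{remark}
We do not settle the question for K3 surfaces. The obstruction used
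for Theorem~\ref{thm:main} vanishes in dimension two; see
Remark~\ref{rem:surfaces}.
\end{remark}

A Chow unstable subscheme has unstable $q$-th Hilbert point for all
large $q$ \cite[Proposition~2.11]{Mumford}. Since the special fiber of a
model has a fixed number of components, the two theorems give the
following statement about moduli.

\begin{corollary}
Asymptotically Chow semistable polarized schemes do not supply limits
for all one-parameter families of simply connected Calabi--Yau
$n$-folds when $n\ge3$, or of principally polarized abelian varieties
of dimension $g\ge4$. Hence they do not give proper moduli stacks
compactifying these moduli problems. The same holds for asymptotic
Hilbert semistability.
\end{corollary}

\subsection{Strategy of the Proof}
As in \cite{Zhang,WangXu}, semistable limits minimize a Chow height. Its
leading term in $r$ is the CM degree, which does not distinguish
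between the Calabi--Yau limits. We therefore compute the next term.
For our double covers, all the candidates are described by piecewise
linear convex functions on an interval. The next term is an average of
the values of a single polynomial at the break points, which are
rational. We choose the polarization so that this polynomial attains
its minimum only at an irrational point. For abelian varieties, we
determine all the semistable limits at each large exponent and count
their components.

\subsection{Organization of the paper}
Section~\ref{sec:heights} introduces the Chow height and restricts the
models that can be asymptotically semistable. In
Section~\ref{sec:covers}, we compute their heights for a degenerating
double cover. Section~\ref{sec:abelian} classifies the semistable
limits of totally degenerate abelian varieties. Both theorems are
proved in Section~\ref{sec:proofs}.

\section{Chow Heights of Lattices}
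\label{sec:heights}

We first express semistable reduction as a minimization problem and
extract the information carried by the leading term. Throughout,
$v$ is the valuation of $K$ with $v(t)=1$, and $(X,L)$ is a smooth
polarized variety of dimension $n$ over $K$. We put
\[
 V_r=H^0(X,rL),\qquad N_r=\dim V_r,\qquad a_0=L^n/n!.
\]

\subsection{Lattices and the Chow Form}

Suppose that $rL$ is very ample, of degree $\delta=r^nL^n$. The Chow
form $C$ of $X$ is a polynomial function on $V_r^{n+1}$, of degree
$\delta$ in each argument, which vanishes on the tuples of sections
with a common zero. A \emph{lattice} in $V_r$ is the $R$-span of a basis.

\begin{definition}
Fix a lattice $\Lambda_r^\circ$, and scale $C$ so that the minimum of
$v(C)$ on $(\Lambda_r^\circ)^{n+1}$ is zero. For a lattice
$\Lambda=\gamma\Lambda_r^\circ$, with $\gamma\in\operatorname{GL}(V_r)$, set
\[
 w(\Lambda)=-v(\det\gamma),\qquad
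 e(\Lambda)=-\min_{\Lambda^{n+1}}v(C),\qquad
 h(\Lambda)=\frac{e(\Lambda)}{(n+1)\delta}-\frac{w(\Lambda)}{N_r}.
\]
We call $h(\Lambda)$ the Chow height. It is unchanged when $\Lambda$ is
multiplied by a scalar, and $h(\Lambda_r^\circ)=0$.
\end{definition}

The number $-e(\Lambda)$ is the least valuation of a coefficient of $C$
in a basis of $\Lambda$. Such a basis embeds $X$ in $\PP^{N_r-1}_K$.
We write $Z(\Lambda)$ for the limit cycle in $\PP^{N_r-1}_\CC$. Its
Chow form is the reduction of $t^{e(\Lambda)}C$. The following
principle is standard (cf.~\cite{Zhang}, \cite[\S2]{WangXu}).

\begin{lemma}\label{lem:minimum}
If $Z(\Lambda)$ is Chow semistable, then $h(\Lambda)\le h(\Lambda')$ for
every lattice $\Lambda'\subset V_r$. Equality holds if and only if
$Z(\Lambda')$ is Chow semistable.
\end{lemma}

\begin{proof}
Choose a homogeneous $\SL_{N_r}$-invariant $P$, of degree $q>0$, which
is nonzero on the Chow form of $Z(\Lambda)$. Evaluate it on
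$t^{e(\Lambda')}C$, written in a basis of $\Lambda'$. A change of basis
by $\gamma$ multiplies $P(C)$ by $(\det\gamma)^{q(n+1)\delta/N_r}$.
Hence the value obtained has valuation
\[
 q(n+1)\delta\,\bigl(h(\Lambda')-h(\Lambda)\bigr).
\]
This is nonnegative, and if it is zero, then $P$ is nonzero on the Chow
form of $Z(\Lambda')$. The converse follows by exchanging the lattices.
\end{proof}

\subsection{Heights of Models}

Let $\Lambda^{(m)}\subset V_{mr}$ be spanned over $R$ by the products of
$m$ elements of $\Lambda$. It is a lattice for $m\gg0$. The Chow line
is the leading term of the Knudsen--Mumford expansion
\cite[Theorem~4]{KnudsenMumford} (cf.~\cite[Proposition~2.11]{Mumford}).
In our notation, this says that
\begin{equation}\label{eq:KM}
 e(\Lambda)-e(\Lambda')
 =(n+1)!\lim_{m\to\infty}
 \frac{w(\Lambda^{(m)})-w(\Lambda'^{(m)})}{m^{n+1}}.
\end{equation}

If $(\cX,\cM)$ is a model and $\cM$ extends $kL$, we write
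$\cL=\cM/k$ and call the multiples of $k$ \emph{admissible}. For large
admissible $r$, the cycle of $\cX_0$ embedded by $|r\cL_0|$ is
$Z(H^0(\cX,r\cL))$. For the rest of this section, fix a model
$(\cX^\circ,\cL^\circ)$ with $k=1$, take
$\Lambda_r^\circ=H^0(\cX^\circ,r\cL^\circ)$, and consider only those
$r$ for which $r\cL^\circ$ is very ample.

\begin{lemma}\label{lem:height-bound}
Suppose that lattices $\Lambda_{mr}\subset V_{mr}$, $m\ge1$, satisfy
$\Lambda_r^{(m)}\subseteq\Lambda_{mr}$ and
$w(\Lambda_{mr})/(mr)^{n+1}\to w_0$. Then
\begin{equation}\label{eq:height-bound}
 h(\Lambda_r)\le\frac{rw_0}{a_0}-\frac{w(\Lambda_r)}{N_r}.
\end{equation}
Equality holds if $\Lambda_{mr}=H^0(\cX,mr\cL)$ for a model on which
$r\cL$ is very ample.
\end{lemma}

\begin{proof}
For $m\gg0$, we have $(\Lambda_r^\circ)^{(m)}=\Lambda^\circ_{mr}$. Thus
\eqref{eq:KM} gives $e(\Lambda_r)\le(n+1)!\,w_0r^{n+1}$. In the last
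case, $\Lambda_r^{(m)}=\Lambda_{mr}$ for $m\gg0$, so equality holds.
\end{proof}

\subsection{Reduction to Log Canonical Places}

The next proposition combines the argument of Wang and Xu
\cite[\S2]{WangXu} with Odaka's description of the minimizers of the CM
degree \cite[\S4]{OdakaFano}. We give the proof in the form we need.

\begin{proposition}\label{prop:lc-places}
Assume that $\cX^\circ$ is defined over $\CC[[t]]$ and is Gorenstein,
with reduced special fiber and trivial relative dualizing sheaf. Assume
also that each base change $\cX^\circ_d$ to $\CC[[t^{1/d}]]$ is normal,
with $(\cX^\circ_d,\cX^\circ_0)$ log canonical. Suppose that the special
fiber of some model is Chow semistable for infinitely many exponents.
Then there is a normal model $(\cX,\cL)$ over some $\CC[[t^{1/d}]]$,
with reduced special fiber, such that
\begin{enumerate}
\item $\Lambda_r=H^0(\cX,r\cL)\otimes R$ minimizes $h$ for infinitely
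many admissible $r$;
\item every component of $\cX_0$ is a log canonical place of
$(\cX^\circ_d,\cX^\circ_0)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The given model is defined over some $\CC[[t^{1/d}]]$. After increasing
$d$, its normalization $\cX$ has reduced special fiber. Choose a regular
projective model $\cY$ of $X$ dominating $\cX$ and $\cX^\circ_d$, and
let $H,H^\circ$ be the pullbacks of $\cL,\cL^\circ$. Twisting by a
multiple of the special fiber does not affect $h$, so we may assume that
the vertical $\QQ$-divisor $D=H-H^\circ$ is effective.

Since $\cX$ and $\cX^\circ_d$ are normal, the higher direct images of
$\cO_\cY$ on them are supported in dimension at most $n-1$ in the
special fibers. The higher cohomology groups of $rH$ and $rH^\circ$
therefore have length $O(r^{n-1})$. Riemann--Roch on the projective
scheme $rD$ gives
\[
 \begin{aligned}
 d\,w(\Lambda_r)&=\chi\bigl(\cO_{rD}(rH)\bigr)+O(r^{n-1})\\
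 &=d\,w_0r^{n+1}
 -\frac{K_\cY\cdot\bigl(H^n-(H^\circ)^n\bigr)}{2\,n!}\,r^n+O(r^{n-1})
 \end{aligned}
\]
for some $w_0$. Normalization has enlarged the lattices by modules of
length $O(r^n)$. It thus leaves $w_0$ unchanged and, by
Lemma~\ref{lem:height-bound}, does not increase the height for large
$r$. Lemma~\ref{lem:minimum} now proves (1).

Represent $K_\cY$ by the divisor of a generator $\Omega$ of the relative
dualizing sheaf of $\cX^\circ_d$. This divisor is exceptional over
$\cX^\circ_d$, so $K_\cY\cdot(H^\circ)^n=0$. A component $E$ of $\cX_0$
has multiplicity one in the fiber. Its log discrepancy with respect to
$(\cX^\circ_d,\cX^\circ_0)$ is consequently
$a_E=\operatorname{ord}_E\Omega$, and $a_E\ge0$. Since $K_X$ is trivial,
$N_r=a_0r^n+O(r^{n-2})$. Lemma~\ref{lem:height-bound} yields
\[
 \lim_{r\to\infty}h(\Lambda_r)
 =\frac1{2d\,L^n}\sum_Ea_E\,(\cL^n\cdot E).
\]
By (1), $h(\Lambda_r)\le h(\Lambda_r^\circ)=0$ for infinitely many $r$.
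As $\cL$ is ample, every $a_E$ vanishes.
\end{proof}

\section{Height Estimates for Double Covers}
\label{sec:covers}

We apply Proposition~\ref{prop:lc-places} to a double cover which splits
into two copies of its base. We describe all the resulting models by
convex functions and compute their heights to order $1/r$. The outcome
is the necessary condition in Proposition~\ref{prop:rational-minimum}.

\subsection{A Degenerating Double Cover}
\label{subsec:cover}

Let $Y$ be a complex Fano manifold of dimension $n\ge3$, with Chern
classes $c_1,c_2$. We assume given
\begin{itemize}
\item a smooth divisor $S=\{G=0\}\in|-K_Y|$;
\item a smooth divisor $\{F=0\}\in|-2K_Y|$ transverse to $S$;
\item a nef line bundle $A$ which is not big, and an integer $b\ge1$.
\end{itemize}
Put $L_Y=A+bS$. Let $\cX^\circ$ be the double cover of
$Y\times\operatorname{Spec}\CC[[t]]$ given by $z^2=G^2+tF$, let
$\cL^\circ$ be the pullback of $L_Y$, and let $(X,L)$ be the generic
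fiber over $K$. With $x=z-G$ and $y=z+G$, the equation becomes
\[
 xy=tF.
\]
The special fiber consists of two copies of $Y$ meeting along $S$.
The relative dualizing sheaf is the pullback of $K_Y+S$, hence is trivial.

For general $t$, the branch divisor is smooth: this follows from
Bertini's theorem away from $\{G=F=0\}$, and from $dF\ne0$ along that
locus. The branch divisor is ample on $Y$, and its reduced preimage is
an isomorphic ample divisor on the cover. By the Lefschetz theorem, the
cover is simply connected, since $Y$ is. Finally,
$h^i(\cO_X)=h^i(\cO_Y)+h^i(K_Y)=0$ for $0<i<n$.

For $\rho\in[0,1]\cap\QQ$, let $v_\rho$ be the monomial valuation along
$S$ extending $v$, with
\[
 v_\rho(x)=\rho,\qquad v_\rho(y)=1-\rho.
\]
Thus $v_0$ and $v_1$ correspond to the components $\{y=0\}$ and
$\{x=0\}$ of $\cX^\circ_0$. We evaluate $v_\rho$ on $V_r$ using local
generators of $\cL^\circ$.

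\begin{lemma}\label{lem:skeleton}
The model $\cX^\circ$ satisfies the assumptions of
Proposition~\ref{prop:lc-places}. Every log canonical place of
$(\cX^\circ_d,\cX^\circ_0)$ is proportional to some $v_\rho$.
\end{lemma}

\begin{proof}
Away from $S$, the family is smooth. Put $\tau=t^{1/d}$. Near a point of
$S\cap\{F=0\}$, the functions $x,y,F$ are part of a coordinate system
on the total space of $-K_Y$. Hence $\cX^\circ_d$ is formally the product
of a smooth germ and the normal toric variety $xy=\tau^dF$, whose toric
boundary is $\operatorname{div}(\tau F)$. The pair remains log canonical
after adding the Cartier divisor $\{F=0\}$, so that divisor contains no
log canonical center. At the other points of $S$, the local model is
$xy=\tau^d$, with toric boundary $\operatorname{div}(\tau)$. Its log
canonical places are the toric divisors.
\end{proof}

\subsection{A Convex Function Associated with a Model}

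For $j\in\ZZ$, choose a complement $U_{r,j}$ to
$G\cdot H^0(Y,rL_Y-(|j|+1)S)$ in $H^0(Y,rL_Y-|j|S)$. Since $A$ is not
big, $U_{r,j}=0$ for $|j|>rb$. Define complex subspaces of $V_r$ by
\[
 E_{r,j}=x^jU_{r,j}\quad(j\ge0),\qquad
 E_{r,j}=(y/t)^{-j}U_{r,j}\quad(j<0).
\]
For $k\ge0$, we have
\begin{equation}\label{eq:tails}
 \sum_{j\ge k}\dim E_{r,j}=\sum_{j\le-k}\dim E_{r,j}=h^0(Y,rL_Y-kS).
\end{equation}
These spaces diagonalize all the $v_\rho$ at once. This is an elementary
instance of valuative independence, studied in general in \cite{BlumLiu}.

\begin{lemma}\label{lem:diagonal}
Let $(s_i)$ be a union of bases of the $E_{r,j}$, with
$s_i\in E_{r,j_i}$. Then $(s_i)$ is a $K$-basis of $V_r$, and
\[
 v_\rho\Bigl(\sum_ia_is_i\Bigr)=\min_i\bigl(v(a_i)+j_i\rho\bigr)
 \qquad(a_i\in K).
\]
\end{lemma}

\begin{proof}
We have $y/t=F/x$, and $U_{r,j}$ restricts injectively to $S$. For
$0<\rho<1$, the initial form of $s_i$ is $x^{j_i}$ times an element of
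$\CC(S)$. For a fixed exponent, these elements are linearly independent
over $\CC$, so no cancellation occurs. On the component $\{y=0\}$, we
have $x=-2G$, and every nonzero element of $E_{r,j}$ has order exactly
$j$ along $S$. The restrictions of the $s_i$ are therefore independent,
which proves the formula for $\rho=0$. For $\rho=1$, apply the same
argument to $t^{-j_i}s_i$ on $\{x=0\}$. The formula implies independence
over $K$, and by \eqref{eq:tails} the number of the $s_i$ is
$h^0(Y,rL_Y)+h^0(Y,rL_Y-S)=N_r$.
\end{proof}

For a function $f$ on $[-b,b]$ with rational values at rational points,
put
\[
 \Lambda_r(f)=\bigoplus_jt^{rf(j/r)}E_{r,j}\otimes_\CC R.
\]
Write $\psi_\alpha(u)=(\alpha-u)_+=\max\{\alpha-u,0\}$. For rational
$\alpha\in[-b,b]$, Lemma~\ref{lem:diagonal} gives
\begin{equation}\label{eq:hinge-lattice}
 \Lambda_r(\psi_\alpha)=\{s\in V_r:\ v_0(s)\ge0,\ v_1(s)\ge r\alpha\}.
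\end{equation}
In particular, $\Lambda_r^\circ=\Lambda_r(\psi_0)$ and
$\Lambda_r(\psi_\alpha)^{(m)}\subseteq\Lambda_{mr}(\psi_\alpha)$.

\begin{proposition}\label{prop:convex-function}
Let $(\cX,\cL)$ be as in Proposition~\ref{prop:lc-places}. Then
$\Lambda_r=\Lambda_r(f)$ for all admissible $r$, where
\[
 f=\mathrm{const}+\sum_i\lambda_i\psi_{\alpha_i},\qquad
 \lambda_i\in\QQ_{>0},\quad\sum_i\lambda_i=1,\quad
 \alpha_i\in[-b,b]\cap\QQ.
\]
Moreover, $r\alpha_i\in\ZZ$ for all sufficiently large admissible $r$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:skeleton}, the components of $\cX_0$ correspond to
finitely many valuations $v_{\rho_l}$. The model is normal and remains
so after base change, because its special fiber is reduced. Hence there
are rational numbers $\beta_l$ such that
\[
 \Lambda_r=\{s\in V_r:\ v_{\rho_l}(s)\ge r\beta_l\text{ for all }l\}.
\]
By Lemma~\ref{lem:diagonal}, this is $\Lambda_r(f)$ for
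$f(u)=\max_l(\beta_l-\rho_lu)$. The function $f$ is convex and piecewise
linear, with rational break points and slopes in $[-1,0]$. Give each
interior break point the jump of $f'$ as its weight, give $b$ the weight
$-f'(b)$, and give $-b$ the weight $1+f'(-b)$, using one-sided
derivatives. Discarding zero weights yields the decomposition.

Whenever $r\cL$ is globally generated, the function
\[
 \varphi(\rho)=\frac1r\min_{s\in\Lambda_r}v_\rho(s)
 =\min_{E_{r,j}\ne0}\Bigl(f(j/r)+\frac jr\rho\Bigr)
\]
is computed by a local generator at the center of $v_\rho$. It is
therefore independent of $r$, and its slopes lie in $\frac1r\ZZ$ for
every large admissible $r$. Let $\alpha_i$ be an interior break point.
For $\rho$ in a nonempty open subinterval of $[0,1]$, the function
$f(u)+\rho u$ is minimized at $\alpha_i$. If $r$ is sufficiently
divisible, then $E_{r,r\alpha_i}\ne0$, since $L_Y-|\alpha_i|S$ is ample.
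Thus $\alpha_i$ is a slope of $\varphi$. The remaining possibilities,
$\alpha_i=\pm b$, are integers.
\end{proof}

\subsection{Riemann Sum Estimates}

The right-hand side of \eqref{eq:height-bound} is affine in $f$, so it
suffices to evaluate it on the $\psi_\alpha$. The reduction of a Chow
weight estimate to Riemann sums of such functions is used in
\cite[\S4]{Li}. Here the sums can be evaluated by Riemann--Roch. Put
\begin{equation}\label{eq:Psi}
 \begin{gathered}
 \mu=\frac{(c_1^2+c_2)\cdot L_Y^{n-2}}{L_Y^n},\\
 \Psi(\sigma)=\int_0^\sigma
 \Bigl((c_2-c_1^2)\cdot(A+uS)^{n-2}-\mu\,(A+uS)^n\Bigr)\,du.
 \end{gathered}
\end{equation}

\begin{lemma}\label{lem:riemann-sum}
For rational $\alpha\in[-b,b]$, the limit
$w_0(\alpha)=\lim w(\Lambda_r(\psi_\alpha))/r^{n+1}$ exists along the
integers $r$ with $r\alpha\in\ZZ$. Uniformly for
$\alpha\in[-b,b]\cap\frac1r\ZZ$,
\[
 \frac{rw_0(\alpha)}{a_0}-\frac{w(\Lambda_r(\psi_\alpha))}{N_r}
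 =\frac{\Psi(b-|\alpha|)-\Psi(b)}{12\,(n-2)!\,a_0\,r}+O(r^{-2}).
\]
\end{lemma}

\begin{proof}
Write $i=r|\alpha|$. If $\alpha\ge0$, then $r(\psi_\alpha-\psi_0)(j/r)$
is the number of $k\in\{1,\ldots,i\}$ with $j<k$. If $\alpha\le0$, it is
minus the number of such $k$ with $j\le-k$. In both cases,
\eqref{eq:tails} gives
\[
 w(\Lambda_r(\psi_\alpha))=T-r\alpha_+N_r,\qquad
 T=\sum_{k=1}^{i}h^0(Y,rL_Y-kS).
\]
The divisors in this sum are nef and $Y$ is Fano, so Kodaira vanishing
lets us replace $h^0$ by $\chi$. In the cohomology ring of $Y$, where
$S=c_1$,
\[
 \begin{gathered}
 \sum_{k=1}^{i}\exp(rL_Y-kS)
 =\frac{rS}{\exp(S)-1}\int_0^{|\alpha|}\exp\bigl(r(L_Y-uS)\bigr)\,du,\\
 \frac{S}{\exp(S)-1}\operatorname{td}(Y)=1+\frac{c_2-c_1^2}{12}+\cdots.
 \end{gathered}
\]
Hence $T=Ir^{n+1}+Jr^{n-1}+O(r^{n-2})$, uniformly in $\alpha$, with
\[
 I=\int_0^{|\alpha|}\frac{(L_Y-uS)^n}{n!}\,du,\qquad
 J=\int_0^{|\alpha|}
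 \frac{(c_2-c_1^2)\cdot(L_Y-uS)^{n-2}}{12\,(n-2)!}\,du.
\]
Similarly, $(1+\exp(-S))\operatorname{td}(Y)=2+(c_1^2+c_2)/6+\cdots$ gives
\[
 N_r=a_0r^n\bigl(1+\kappa r^{-2}+O(r^{-3})\bigr),\qquad
 \kappa=\frac{n!\,\mu}{12\,(n-2)!}.
\]
Thus $w_0(\alpha)=I-\alpha_+a_0$, and the expression in the lemma is
\[
 \frac{rI}{a_0}-\frac T{N_r}=\frac{\kappa I-J}{a_0r}+O(r^{-2}).
\]
Since $L_Y-uS=A+(b-u)S$, we have
$12\,(n-2)!\,(\kappa I-J)=\Psi(b-|\alpha|)-\Psi(b)$.
\end{proof}

\subsection{Comparison of the Heights}

\begin{proposition}\label{prop:rational-minimum}
Suppose that $(X,L)$ has a model whose special fiber is Chow semistable
for infinitely many exponents. Then the minimum of $\Psi$ on $[0,b]$ is
attained at a rational point.
\end{proposition}

\begin{proof}
Take the model given by Proposition~\ref{prop:lc-places}, and its
function $f$ from Proposition~\ref{prop:convex-function}. The constant
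term of $f$ does not affect the height. Put $C_0=12\,(n-2)!\,a_0$. The
equality case of Lemma~\ref{lem:height-bound} and
Lemma~\ref{lem:riemann-sum} give, for large admissible $r$,
\[
 C_0\,r\,h(\Lambda_r)
 =\sum_i\lambda_i\Psi(b-|\alpha_i|)-\Psi(b)+O(1/r).
\]
Let $\sigma_0$ minimize $\Psi$ on $[0,b]$, and put
$\alpha(r)=\lfloor r(b-\sigma_0)\rfloor/r$. By
\eqref{eq:hinge-lattice}, the inequality in
Lemma~\ref{lem:height-bound} applies to $\Lambda_r(\psi_{\alpha(r)})$.
It gives
\[
 C_0\,r\,h\bigl(\Lambda_r(\psi_{\alpha(r)})\bigr)
 \le\Psi(\sigma_0)-\Psi(b)+O(1/r).
\]
Since $\Lambda_r$ minimizes $h$ for infinitely many $r$, we obtain
$\sum_i\lambda_i\Psi(b-|\alpha_i|)\le\Psi(\sigma_0)$. Each of the
rational numbers $b-|\alpha_i|$ therefore minimizes $\Psi$.
\end{proof}

\begin{remark}\label{rem:surfaces}
For $n=2$, the integrand in \eqref{eq:Psi} is decreasing. Then $\Psi$ is
concave, and its minimum is attained at $0$ or $b$.
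\end{remark}

\section{Semistable Limits of Abelian Varieties}
\label{sec:abelian}

Let $(X,L)$ now be a totally degenerate principally polarized abelian
variety of dimension $g$. We determine all the lattices with semistable
reduction, and then estimate the number of components of their limits.
Only Lemma~\ref{lem:minimum} is needed from the preceding sections.

\subsection{Lattices of Theta Functions}

We use the uniformization of \cite{MumfordAV} and
\cite[Chapters~II--III]{FaltingsChai}. There are a lattice $M$ of rank
$g$ and a symmetric bimultiplicative map
$\beta:M_\QQ\times M_\QQ\to K^\times$ with the following properties.
The form $Q(u)=v(\beta(u,u))$ is positive definite; up to a positive
factor, it is the monodromy form. The variety $X$ is the analytic
quotient of $\mathbb T=\operatorname{Spec}K[M]$ by the periods
$\nu\mapsto\beta(m,\nu)^2$, $m\in M$. After a translation of $L$, the
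space $V_r$ has the basis
\[
 \theta_\mu=\sum_{\nu\in\mu+rM}\beta(\nu,\nu/r)\,z^\nu,
 \qquad\mu\in M/rM.
\]

Let $Q_r$ be the largest convex function on $M_\RR$ which agrees with
$Q$ on $\frac1rM$. By the \emph{cells} of a piecewise linear convex
function, we mean its maximal domains of linearity. The cells of $Q_1$
form the Delaunay decomposition $\Del$, and those of $Q_r$ form
$\frac1r\Del$. The lattice points of a Delaunay cell are its vertices.

\begin{definition}
Let $\cC_r$ be the set of convex functions $f$ on $M_\RR$ which are
affine on each cell of $\frac1r\Del$, rational on $\frac1rM$, and such
that $f-Q$ is $M$-periodic. Call $f\in\cC_r$ \emph{strict} if its cells
are exactly those of $\frac1r\Del$. For any $f$ such that $f-Q$ is
periodic and rational on $\frac1rM$, put
\[
 \Theta_r(f)=\bigoplus_\mu R\,t^{r(f-Q)(\mu/r)}\theta_\mu.
\]
\end{definition}

In this basis of $\Theta_r(f)$, the coefficient of $z^\nu$ has valuation
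$rf(\nu/r)$. We give $M_\RR$ the inner product defined by $Q$. If
$f\in\cC_r$ has gradient $2u_P$ on a cell $P$, then for $u\in P$ and
$m\in M$,
\[
 Q(u+m)-Q(u)=f(u+m)-f(u)\ge2\langle u_P,m\rangle.
\]
Equivalently,
\begin{equation}\label{eq:voronoi}
 P-u_P\text{ is contained in the Voronoi cell of }(M,Q).
\end{equation}
In particular, $rP$ is a bounded lattice polytope.

\begin{lemma}\label{lem:support}
Let $r\ge3$ and $f\in\cC_r$.
\begin{enumerate}
\item If $x\in\mathbb T(K)$ and $\xi\in M_\QQ^\vee$ is given by
$\xi(\nu)=v(x^\nu)$, then
\[
 \min_{\theta\in\Theta_r(f)}v(\theta(x))=r\min_{M_\RR}(f+\xi).
\]
\item The support of $Z(\Theta_r(f))$ is the union of irreducible
varieties $Z_P$ of dimension $g$, indexed by the cells of $f$ modulo
$M$. The coordinate with index $\mu$ is nonzero on $Z_P$ if and only if
$\mu+rM$ meets $rP$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P$ be any face of the cell decomposition of $f$. We claim that some
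lattice point of $rP$ is congruent modulo $rM$ to no other. Among the
faces of $rP$ with a lattice point in their relative interior, choose
one, $\Gamma$, of maximal dimension, and let $\nu$ be such a point.
Suppose that $\nu+rm\in rP$ with $0\ne m\in M$. By periodicity,
$\Gamma+rm$ is also a face of $rP$. The smallest face containing
$\nu+m$ contains both $\Gamma$ and $\Gamma+rm$, and so has larger
dimension. This contradiction proves the claim.

Given $x$, let $P$ be the face on which $f+\xi$ is minimal. In the basis
of $\Theta_r(f)$ evaluated at $x$, the terms of least valuation are
those with $\nu\in rP$. By the claim, some basis element contains exactly
one of them. This proves (1). It also shows that the reduction of $x$ is
\[
 \Bigl[\sum_{\nu\in rP\cap(\mu+rM)}\bar\beta_\nu\,\bar x^\nu\Bigr]_\mu,
\]
where $\bar\beta_\nu\ne0$ and $\bar x$ are the leading Puiseux
coefficients of $\beta(\nu,\nu/r)$ and $x$.

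For a cell $P$, consider the projective toric variety defined by the
monomials $\bar\beta_\nu z^\nu$, $\nu\in rP\cap M$. The claim, applied
to all faces of $P$, shows that summing the coordinates in each class
modulo $rM$ defines a morphism on this variety. The morphism is finite;
let $Z_P$ be its image. The reductions above fill out the union of the
$Z_P$. They also fill out the support of $Z(\Theta_r(f))$, since every
closed point of a flat limit lifts to a $K$-point. This proves (2).
\end{proof}

Fix $r_1\ge3$ such that, for $r\ge r_1$, the union of the Delaunay cells
containing a given vertex injects into $M_\RR/rM$. We call a function
$\eta$ on $M_\RR$ \emph{cellwise affine} if it is $M$-periodic and
affine on each cell of $\frac1r\Del$.

\begin{lemma}\label{lem:stabilizer}
Let $r\ge r_1$, and let $f\in\cC_r$ be strict. The varieties $Z_P$ are
distinct. A one-parameter subgroup of $\SL_{N_r}$ preserves
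$Z(\Theta_r(f))$ if and only if it is diagonal in the theta basis, with
weights $\eta(\mu/r)$ for a cellwise affine function $\eta$.
\end{lemma}

\begin{proof}
By the choice of $r_1$, the variety $Z_P$ is the toric variety embedded
by the vertices of $P$. It spans the coordinate subspace indexed by
them. These subspaces are distinct, and each coordinate point is the
intersection of those containing it. A connected group preserving the
cycle preserves every $Z_P$, so it fixes the coordinate points and is
diagonal. A diagonal one-parameter subgroup preserves $Z_P$ exactly when
its weights are affine on the vertices of $P$.
\end{proof}

\subsection{Classification of the Semistable Lattices}

We begin with the known polystable limit
(cf.~\cite{Nakamura}, \cite{Goto}).

\begin{lemma}\label{lem:polystable}
For $r\ge3$, the Chow form of $Z(\Theta_r(Q_r))$ has closed
$\SL_{N_r}$-orbit.
\end{lemma}

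\begin{proof}
Translation by an $r$-torsion point of $\mathbb T$ multiplies the
$\theta_\mu$ by a character of $M/rM$. For $m\in M$, translation by the
point $\nu\mapsto\beta(m/r,\nu)^2$, followed by multiplication by
$\beta(m,m/r)z^m$, sends $\theta_\mu$ to $\theta_{\mu+m}$. These constant
matrices generate a finite group acting irreducibly on $\CC^{N_r}$. They
preserve $X$, and hence its limit. After rescaling them to have
determinant one, they fix a tensor power of its Chow form. By Kempf's
theorem \cite[Corollary~5.1]{Kempf}, a vector whose stabilizer lies in no
proper parabolic subgroup has closed orbit.
\end{proof}

\begin{proposition}\label{prop:classification}
Let $r\ge r_1$. For a lattice $\Lambda\subset V_r$, the cycle
$Z(\Lambda)$ is Chow semistable if and only if $\Lambda=\Theta_r(f)$ for
some $f\in\cC_r$.
\end{proposition}

\begin{proof}
Choose a basis $(s_i)$ of $\Theta_r(Q_r)$ such that
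$\Lambda=\bigoplus Rt^{a_i}s_i$. Rescaling $\Lambda$ corresponds to
adding a constant to $f$, so we may assume $\sum a_i=0$. For
$\tau\in\QQ$, put
\[
 \Lambda^\tau=\bigoplus_iR\,t^{\tau a_i}s_i,
\]
and view $Z(\Lambda^\tau)$ in these coordinates. Let $\lambda$ be the
diagonal one-parameter subgroup whose weights are a positive multiple of
$(-a_i)$. The valuation of each coefficient of the Chow form is affine
in $\tau$, with slope proportional to its $\lambda$-weight. Thus
$h(\Lambda^\tau)$ is convex and piecewise linear, with rational break
points. It is affine near $\tau$ exactly when $\lambda$ preserves
$Z(\Lambda^\tau)$. In that case, its slope is proportional to the weight
of $\lambda$ on the Chow form of this cycle.

Suppose first that $\Lambda=\Theta_r(f)$ with $f\in\cC_r$, and use the
theta basis. Then $\Lambda^\tau=\Theta_r((1-\tau)Q_r+\tau f)$, and the
function appearing here is strict for $0\le\tau<1$. By
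Lemma~\ref{lem:stabilizer}, $h(\Lambda^\tau)$ is affine on $[0,1]$. Its
slope is zero, because $\lambda$ preserves the semistable cycle
$Z(\Lambda^0)$. Lemma~\ref{lem:minimum} shows that $Z(\Lambda)$ is
semistable.

Conversely, suppose that $Z(\Lambda)$ is semistable. By
Lemma~\ref{lem:minimum} and convexity, $h(\Lambda^\tau)$ is constant on
$[0,1]$. For $0<\tau<1$, the Chow form of $Z(\Lambda^\tau)$ is then the
limit of that of $Z(\Lambda^0)$ under $\lambda$. By
Lemma~\ref{lem:polystable},
\begin{equation}\label{eq:same-orbit}
 Z(\Lambda^\tau)\text{ is projectively equivalent to }Z(\Lambda^0)
 \qquad(0\le\tau<1).
\end{equation}
If the limit of a vector under $\lambda$ lies in its orbit, then it lies
in its orbit under the unipotent radical of the parabolic subgroup of
$\lambda$ \cite[Theorem~3.3]{BMRT}. This parabolic subgroup preserves
each $\Lambda^\tau$ with $\tau\ge0$. After changing the basis $(s_i)$,
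we may therefore assume that $\lambda$ preserves $Z(\Lambda^\tau)$ for
$\tau=0$, as well as for $0<\tau<1$.

Suppose that $0\le\tau<1$ and that $\Lambda^\tau=\Theta_r(f)$ with
$f\in\cC_r$ strict. By Lemma~\ref{lem:stabilizer}, $\lambda$ is diagonal
in the reduction of the theta basis. In the transition matrix between
this basis and $(t^{\tau a_i}s_i)$, the entries joining different weights
thus have positive valuation. Hence there is a cellwise affine function
$\eta_\tau$ such that
\begin{equation}\label{eq:local-path}
 \Lambda^{\tau+\epsilon}=\Theta_r(f+\epsilon\eta_\tau)
 \qquad(\epsilon\in\QQ,\ |\epsilon|\ll1).
\end{equation}

Apply this at $\tau=0$, and put $f_\tau=Q_r+\tau\eta_0$. The condition
$\Lambda^\tau=\Theta_r(f_\tau)$ says that a transition matrix and its
inverse are integral. This amounts to finitely many linear inequalities
in $\tau$. Within $[0,1]$, it therefore holds on an interval
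$[0,\tau_0]$, with $\tau_0>0$ rational. The function $f_\tau$ is a strict
element of $\cC_r$ whenever $0\le\tau\le\tau_0$ and $\tau<1$. Indeed, the
first value at which this failed would be rational, and $f_\tau$ would
then lie in $\cC_r$ and have fewer cells modulo $M$ than $Q_r$. By
Lemmas~\ref{lem:support} and~\ref{lem:stabilizer}, $Z(\Lambda^\tau)$
would have fewer components than $Z(\Lambda^0)$, contrary to
\eqref{eq:same-orbit}.

If $\tau_0<1$, we may apply \eqref{eq:local-path} at $\tau_0$. Negative
values of $\epsilon$ show that $\eta_{\tau_0}=\eta_0$, and positive
values then contradict the maximality of $\tau_0$. Thus $\tau_0=1$ and
$\Lambda=\Theta_r(f_1)$. As a limit of convex functions, $f_1$ is convex,
so it belongs to $\cC_r$.
\end{proof}

\subsection{Counting Cells}

Let $n(f)$ denote the number of cells of $f$ modulo $M$. The description
of matroidal forms by hyperplane arrangements which appears in the next
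proof is classical \cite{ErdahlRyshkov}.

\begin{proposition}\label{prop:cell-count}
If $Q$ is matroidal, then $Q_1\in\cC_r$ for every $r$. Otherwise, there
is $c>0$ such that $n(f)\ge cr$ for every $r$ and every $f\in\cC_r$.
\end{proposition}

\begin{proof}
Let $\chi$ be the piecewise linear interpolation of $u\mapsto u^2$ at the
integers. Suppose that $Q=\sum p_i\ell_i^2$ is matroidal. The chambers of
the arrangement $\{\ell_i\in\ZZ\}$ have their vertices in $M$. The convex
function $\sum p_i\chi(\ell_i)$ has these chambers as its cells and agrees
with $Q$ on $M$, so it equals $Q_1$. Then $\frac1r\Del$ is cut out by
$\{\ell_i\in\frac1r\ZZ\}$. It refines $\Del$, and hence $Q_1\in\cC_r$.

For general $Q$, let $\pm\ell_1,\ldots,\pm\ell_k\in M^\vee$ be the
primitive normals to the walls, or faces of codimension one, of $\Del$.
Call $\ell_i$ \emph{full} if the hyperplane $\{\ell_i=0\}$ is a union of
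walls. All walls normal to $\ell_i$ lie in $M$-translates of this
hyperplane. If $\ell_i$ is not full, the part of the hyperplane not
covered by the walls lying in it is nonempty and periodic under a lattice
of rank $g-1$. It therefore meets every ball of some fixed radius in the
hyperplane.

Let $f\in\cC_r$; the constants below depend only on $Q$. By
\eqref{eq:voronoi}, the cells of $f$ have bounded diameter, and the jump
of the gradient across each facet is bounded. Each cell is convex, so it
has at most $2k$ facets. A facet normal to a non-full $\ell_i$ is a convex
union of walls of $\frac1r\Del$. It thus has inradius $O(1/r)$, and
consequently $(g-1)$-dimensional volume $O(1/r)$.

The distributional Hessian of $f$ is supported on the facets. On a facet
normal to $\ell_i$, it is a bounded nonnegative multiple of
$\ell_i\otimes\ell_i$ times the surface measure. Since $f-Q$ is periodic,
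the Hessians of $f$ and $Q$ have the same integral over $M_\RR/M$. We
obtain
\[
 Q=\sum_{i=1}^kp_i(f)\,\ell_i^2,\qquad p_i(f)\ge0,\qquad
 p_i(f)=O\bigl(n(f)/r\bigr)\ \text{if $\ell_i$ is not full}.
\]

Suppose that $n(f)/r$ can be arbitrarily small. A finitely generated cone
is closed, so $Q=\sum p_i\ell_i^2$ with $p_i>0$, where the sum now runs
over some of the full forms. For these forms, no hyperplane
$\{\ell_i=j\}$, $j\in\ZZ$, meets the interior of a Delaunay cell. Hence
$\sum p_i\chi(\ell_i)$ is affine on each Delaunay cell, and it equals
$Q_1$. The Delaunay cells are therefore the chambers of the arrangement.
Any point where $g$ independent forms $\ell_i$ take integral values is a
vertex, and so lies in $M$. These $g$ forms are thus a basis of $M^\vee$,
and $Q$ is matroidal.
\end{proof}

\section{Proof of the Main Theorems}
\label{sec:proofs}

It remains to find double covers for which the necessary condition of
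Proposition~\ref{prop:rational-minimum} fails, and to assemble the
results of Section~\ref{sec:abelian}.

\subsection{The Choice of the Fano Manifold}

Let $Z$ be a del Pezzo surface of degree one if $n=3$. For $n\ge4$, let
$Z$ be a double cover of $\PP^{n-1}$ branched along a smooth hypersurface
of degree $2n-2$, so that $-K_Z$ is the pullback of the hyperplane class
$H$. In the latter case,
\[
 c(Z)=\frac{(1+H)^n\,(1+(n-1)H)}{1+(2n-2)H}.
\]
Thus $c_2(Z)\cdot(-K_Z)^{n-3}=\gamma\,(-K_Z)^{n-1}$, where
\[
 \gamma=11\quad(n=3),\qquad
 \gamma=\frac{(n-1)(3n-4)}2\ge n(n-1)\quad(n\ge4).
\]
In both cases,
\begin{equation}\label{eq:p}
 p:=(\gamma-1)(n-2)-1>n(n-1).
\end{equation}

Put $Y=\PP^1\times Z$, and let $A$ be the pullback of $-K_Z$. It is nef
and not big. For $n\ge4$, the system $|-K_Y|$ is base-point-free. For
$n=3$, its members are $\{q_0s_0+q_1s_1=0\}$, where $q_0,q_1$ are binary
quadratic forms and $s_0,s_1$ span $H^0(Z,-K_Z)$. At the base point of
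this pencil, $ds_0$ and $ds_1$ are independent. The member is therefore
smooth along the base locus when $q_0,q_1$ have no common zero. In all
cases, a general $S\in|-K_Y|$ is smooth. Since $|-2K_Y|$ is
base-point-free, a general $F$ satisfies the conditions of
Subsection~\ref{subsec:cover}.

\subsection{An Irrational Minimum}

\begin{lemma}\label{lem:irrational}
For all sufficiently large $b$, the function $\Psi$ has a unique minimum
point on $[0,b]$, and this point is irrational. For $n=3$, this holds
with $b=6$.
\end{lemma}

\begin{proof}
Let $B$ be the class of a fiber of $Y\to\PP^1$. Then $B^2=0$, $A^n=0$, and
\[
 c_1=A+2B,\qquad c_2=c_2(Z)+2AB,\qquad A+uS=(u+1)A+2uB.
\]
With $\Delta=2(-K_Z)^{n-1}$, we find
\[
 \begin{aligned}
 (A+uS)^n&=\Delta\,n\,u(u+1)^{n-1},\\
 (c_2-c_1^2)\cdot(A+uS)^{n-2}&=\Delta\,(u+1)^{n-3}(pu-1),\\
 (c_2+c_1^2)\cdot(A+uS)^{n-2}&=\Delta\,(u+1)^{n-3}\bigl((p+2n)u+3\bigr).
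 \end{aligned}
\]
Put $D=(p+2n)b+3$. Substitution in \eqref{eq:Psi} gives
\[
 \Psi'(u)=\Delta\,(u+1)^{n-3}q(u),\qquad
 q(u)=pu-1-\epsilon\,u(u+1)^2,\qquad
 \epsilon=\frac{D}{b(b+1)^2}.
\]
The cubic $q$ is strictly concave on $[0,\infty)$, with $q(1/p)<0$ and
$q(b)=-2nb-4<0$. For large $b$, we have $q(2/p)>0$. Thus $q$ has exactly
two roots in $[0,b]$, and the smaller one, $\sigma_0$, lies in
$(1/p,2/p)$. The function $\Psi$ decreases, then increases, and then
decreases. Its minimum can occur only at $\sigma_0$ or $b$. We have
$\Psi(\sigma_0)<\Psi(0)=0$, whereas \eqref{eq:p} gives
\[
 \lim_{b\to\infty}\frac{\Psi(b)}{\Delta\,b^{n-1}}
 =\frac p{n-1}-\frac{p+2n}{n+1}
 =\frac{2\bigl(p-n(n-1)\bigr)}{n^2-1}>0.
\]
Hence $\sigma_0$ is the unique minimum point for large $b$.

The polynomial $-b(b+1)^2q$ has integer coefficients and leading
coefficient $D$. If $\sigma_0$ were rational, then $D\sigma_0$ would be
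an integer, and
\[
 \frac1D\le p\sigma_0-1=\epsilon\,\sigma_0(\sigma_0+1)^2
 <\frac{4D}{b(b+1)^2}.
\]
This is impossible for large $b$, because $D=O(b)$.

For $n=3$ and $b=6$, we have $p=9$ and
\[
 -98\,q(u)=31u^3+62u^2-851u+98,\qquad \Psi(6)=\frac{111}{49}\,\Delta>0.
\]
Here $q(3/31)<0<q(4/31)$. The unique minimum point is therefore a root
strictly between $3/31$ and $4/31$. It is irrational, since a rational
root has denominator dividing $31$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Take $Y$ and $A$ as above, and choose $b$ as in
Lemma~\ref{lem:irrational}. By Subsection~\ref{subsec:cover}, the double
covers $z^2=G^2+tF$ are simply connected Calabi--Yau manifolds for $t$ in
a punctured neighborhood of $0$. We polarize them by the pullback of
$A+bS$. The minimum of $\Psi$ is attained at no rational point. By
Proposition~\ref{prop:rational-minimum}, the special fiber of any model is
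Chow semistable for only finitely many exponents.
\qed

\subsection{Proof of Theorem~\ref{thm:abelian}}
Suppose that $Q$ is matroidal. Embed $X$ by a basis of $\Theta_3(Q_1)$.
Let $\cX$ be the normalization of its closure, taken after a base change
which makes the special fiber reduced, and let $\cM$ be the pullback of
$\cO(1)$. Put $r=3m$. By normality, a section
$\theta=\sum c_\nu z^\nu\in V_r$ extends to $\cM^{\otimes m}$ if and only
if it is integral at every $K$-point. By Lemma~\ref{lem:support}(1), this
means that
\[
 v(\theta(x))\ge r\min(Q_1+\xi)
\]
for every $x\in\mathbb T(K)$, with $\xi$ as in that lemma. For a general
$x$ with given $\xi$, the left-hand side equals
$\min_\nu(v(c_\nu)+\xi(\nu))$. Since $Q_1$ is convex with rational
slopes, the condition is equivalent to $v(c_\nu)\ge rQ_1(\nu/r)$ for all
$\nu$. Thus $H^0(\cX,\cM^{\otimes m})=\Theta_r(Q_1)$.
Propositions~\ref{prop:classification} and~\ref{prop:cell-count} now
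prove (1).

Suppose that $Q$ is not matroidal, and let $r\ge r_1$. By the same two
propositions, every semistable limit is $Z(\Theta_r(f))$ for some
$f\in\cC_r$ with $n(f)\ge cr$. By Lemma~\ref{lem:support}(2), cells giving
the same component $Z_P$ have $M$-translates through a common point of
$\frac1rM$. Their number is at most the number of Delaunay cells at a
vertex, which is independent of $r$. This proves (2), with a smaller
constant.

For $g\le3$, Selling's reduction writes every positive definite form as
$\sum_{0\le i<j\le g}p_{ij}(u_i-u_j)^2$ with $p_{ij}\ge0$, where $u_0=0$
and $u_1,\ldots,u_g$ is a basis of $M^\vee$ \cite{ConwaySloane}. Such a
form is matroidal. For $g\ge4$, take the lattice $D_4\oplus\ZZ^{g-4}$ and
$\beta(u,u')=t^{\langle u,u'\rangle}$. The Delaunay cells of $D_4$ are
regular cross-polytopes, three of which meet along each face of
codimension two. The product decomposition also has such a face. In a
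hyperplane arrangement, an even number of chambers meet along every face
of codimension two. Hence this form is not matroidal.
\qed

\end{document}
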